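# ℂ(t) has the independence property, and every function field has TP₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the field ℂ(t) interprets the lattice of finite subsets of an infinite set. So does the function field of any curve over any algebraically closed field of characteristic 0. We deduce that every finitely generated transcendental extension of any field has the tree property of the second kind. This settles Shelah's conjecture on NIP fields for all function fields. The main tool is a multiplicative character on isogeny classes of abelian varieties.

## 1. Introduction

A *function field* is a finitely generated transcendental extension of some field. Fields are considered in the language of rings. Definitions and interpretations may use parameters.

Shelah's conjecture says that an infinite field without the independence property (an NIP field) is separably closed, is real closed, or has a nontrivial henselian valuation. A function field is none of these, so it should have the independence property.

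### Previous results

The conjecture is known for fields of finite dp-rank (Johnson [Jo]). Function fields of positive characteristic have the tree property of the second kind (TP₂), by a theorem of Chernikov, Kaplan and Simon [CKS]. Many function fields of characteristic 0 interpret arithmetic, for example ℝ(t) (Denef [De]) and ℂ(t₁,t₂) (Kim and Roush [KR]).

The resistant case is ℂ(t), which was even proposed as a possible stable field [JTWY]. The best results on it are the following.

* Scanlon [Sc], recording an argument he learned from Pheidas, showed that ℂ(t) defines isogeny of elliptic curves and the set of CM $j$-invariants. He proved that ℂ with a predicate for the latter set is stable.
* In November 2026, Dembner and Franklin [DF] and, independently, Conant, Freitag, Terry and Ye [CFTY] proved that ℂ(t) has the strict order property, and so is unstable.

The strict order property is compatible with NIP, as ℝ and ℚₚ show. To my knowledge it has remained open whether ℂ(t) is NIP.

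### New results

Let $\mathrm{Fin}$ be the set of finite subsets of a countably infinite set, ordered by inclusion.

**Theorem A.** *Let $K$ be the function field of a curve over an algebraically closed field $k$ of characteristic $0$, for example $\mathbb C(t)$ or $\overline{\mathbb Q}(t)$. Then $K$ interprets $\mathrm{Fin}$. In particular, $K$ has TP₂, the independence property and the strict order property.*

**Theorem B.** *Every function field has TP₂. Hence no function field is NIP, simple or stable.*

Let $\mathrm{Isog}_g$ be the isogeny relation on the moduli space of principally polarized abelian varieties of dimension $g$ over $k$, with level 3 structure. Theorem A follows from the next result.

**Theorem C.** *Let $K$ and $k$ be as in Theorem A.*

1. *The structure $(k,+,\cdot,\mathrm{Isog}_4)$ interprets $\mathrm{Fin}$.*
2. *The subfield $k$ and every relation $\mathrm{Isog}_g$ are definable in $K$.*

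Scanlon asked whether $(\mathbb C,+,\cdot,\mathrm{Isog}_1)$ is stable [Sc, Question 5.5]. Part 1 shows that the analogue for fourfolds is false. I do not settle his question for elliptic curves. Nor do I settle the decidability of ℂ(t), since $\mathrm{Fin}$ has a decidable theory.

### Method

The method resembles the work of Hakobyan and Tran [HT] on a field with a multiplicative character into ℂ. Their key idea is that, on a small set of special points, algebraic relations amount to multiplicative relations among values of a character. The induced structure can then be computed in a group. They obtain this from Mann's theorem and use it to prove ω-stability.

A similar pattern holds for isogeny classes, with a discriminant as the character $\chi$ and Landherr's theorem in place of Mann's. The isogeny class of a product $A\times A'$ of surfaces with no common factor meets one fixed algebraic set exactly when $1\in\chi(A)\chi(A')$. The character takes a single value on a simple quaternionic surface, but a whole subgroup of values on the square of a CM elliptic curve. This gives a definable family of subgroups, and the conclusion is the opposite of stability.

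A step in Section 5 resembles a second principle from [HT, §6], that a small family of proper subvarieties cannot cover an irreducible variety. No theorem of [HT] is needed.

## 2. Standard facts

A formula $\varphi(x;y)$ has **TP₂** if for every $n$ there is an $n\times n$ array of instances $\varphi(x;b_{\mu\nu})$ such that:

* the instances in each row are pairwise inconsistent;
* every choice of one instance from each row is consistent.

TP₂ implies the independence property and the failure of simplicity. A structure that interprets a structure with TP₂ has TP₂.

In Sections 2–5, $k$ is algebraically closed of characteristic 0. For abelian varieties write $r(A,B)=\operatorname{rank}\operatorname{Hom}(A,B)$ and $\operatorname{End}^0A=\operatorname{End}A\otimes\mathbb Q$. We use the following known results.

**(F1) Base change** [Mu]. Homomorphisms, polarizations and finite subgroups of abelian varieties are unchanged by extensions of algebraically closed fields of characteristic 0. Thus statements about finitely many abelian varieties and their isogeny classes can be checked over ℂ. Every abelian variety over $k$ is isogenous to a principally polarized one.

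**(F2) Specialization** (Serre, Noot, Masser, André; see [MP, Theorem 1.1 and §1.3]). Let $\mathcal A\to U$ be an abelian scheme over an irreducible $k$-variety, with geometric generic fibre $A_{\bar\eta}$. Then for some $u\in U(k)$ the specialization map $\operatorname{End}A_{\bar\eta}\to\operatorname{End}A_u$ is an isomorphism.

Applying this to $\mathcal A\times B$, for a fixed $B$, gives $u$ with $r(A_u,B)=r(A_{\bar\eta},B)$.

**(F3) Landherr's theorem** [La]. Nondegenerate hermitian forms over $\mathbb Q(i)$ are classified by their dimension, their signature, and their determinant in $\mathbb Q^\times/N(\mathbb Q(i)^\times)$.

**(F4) Quaternionic surfaces** ([Sh]; see [BL, Chapter 9]). Every indefinite quaternion division algebra over ℚ is $\operatorname{End}^0A$ for some complex abelian surface $A$.

Spreading $A$ out over a $\overline{\mathbb Q}$-variety and applying (F2) gives such a surface over $\overline{\mathbb Q}$, hence over $k$.

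**(F5) Moduli** ([MFK, Chapter 7], [Mu, §21]). Principally polarized abelian varieties of dimension $g$ with symplectic level 3 structure have a quasi-projective fine moduli space $M_g$ over $k$. The universal family is projective over $M_g$. An automorphism of a polarized abelian variety that is trivial on the 3-torsion is the identity.

**(F6) Lefschetz theory** [Vo, Chapters 1–3]. Let $Y'$ be a smooth hyperplane section of a smooth connected complex projective variety $Y$ of dimension at least 2. Then $Y'$ is connected and $H^1(Y,\mathbb Q)\to H^1(Y',\mathbb Q)$ is injective. This map is bijective if $\dim Y\ge3$.

If $Y$ is a surface, a general pencil of hyperplane sections is a Lefschetz pencil. Its monodromy group on $H^1(Y',\mathbb Q)$ is generated by transvections $x\mapsto x\pm\langle x,\delta\rangle\delta$. The space of monodromy invariants is the image of $H^1(Y,\mathbb Q)$.

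## 3. The discriminant character

Let $\mathcal P$ be the set of primes congruent to 3 modulo 4. For finite $S\subseteq\mathcal P$ put $d_S=\prod_{p\in S}p$. By the two-squares theorem, the numbers $d_S$ form a complete set of representatives for the group
$$\Gamma=\mathbb Q^\times/\pm N(\mathbb Q(i)^\times),$$
which has exponent 2.

Let $D_S$ be the quaternion algebra over ℚ with generators $\iota,j$ and relations
$$\iota^2=-1,\qquad j^2=d_S,\qquad \iota j=-j\iota .$$
It is indefinite. Its set of ramified primes is $S$ if $|S|$ is even, and $S\cup\{2\}$ if $|S|$ is odd.

Let $A$ be a complex abelian variety, let $V=H_1(A,\mathbb Q)$, and let $J$ be the complex structure on $V_{\mathbb R}$. Then $\operatorname{End}^0A$ is the algebra of endomorphisms of $V$ that commute with $J$. A *rational polarization* is a $J$-invariant alternating form $\psi:V\times V\to\mathbb Q$ with $\psi(x,Jx)>0$ for all nonzero $x\in V_{\mathbb R}$.

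A *Gaussian structure* on $A$ is a pair $(\iota,\psi)$, where $\iota\in\operatorname{End}^0A$ has square $-1$ and $\psi$ is a rational polarization with $\psi(\iota x,\iota y)=\psi(x,y)$. Letting $i$ act as $\iota$ makes $V$ a $\mathbb Q(i)$-vector space. It carries the nondegenerate hermitian form
$$h(x,y)=\psi(x,\iota y)-i\,\psi(x,y),$$
which is linear in $x$. Define
$$\chi(A)=\{\det h:\ (\iota,\psi)\text{ is a Gaussian structure on }A\}\subseteq\Gamma .$$
This set may be empty. It depends only on the isogeny class of $A$.

The invariant $\det h$ is the classical discriminant from the theory of abelian varieties of Weil type [vG]. Its behaviour on products was used by Schoen [Sch], and its link with quaternion algebras goes back to Shimura [Sh]. We prove the three properties we need.

**Lemma 3.1.** *If $\operatorname{Hom}(A,A')=0$, then $\chi(A\times A')=\chi(A)\chi(A')$.*

*Proof.* The varieties $A$ and $A'$ have no common isogeny factor. So every endomorphism of $A\times A'$ preserves the summands of $V\oplus V'$. These summands are orthogonal for every rational polarization, because its restriction to $V\times V'$ defines an element of $\operatorname{Hom}(A,A'^\vee)\otimes\mathbb Q=0$.

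Hence the Gaussian structures on $A\times A'$ are exactly the orthogonal sums of Gaussian structures on the factors. Determinants multiply in orthogonal sums. ∎

**Lemma 3.2.** *We have $1\in\chi(A)$ if and only if $A$ is isogenous to a principally polarized abelian variety with a polarization-preserving automorphism of square $-1$.*

*Proof.* Such a variety gives a Gaussian structure on $A$ and an $\iota$-stable lattice $\Lambda\subset V$ that is self-dual for $\psi$. Then $\Lambda$ is a free $\mathbb Z[i]$-module that is self-dual for $h$. Its Gram determinant is a real unit of $\mathbb Z[i]$, so it is $\pm1$.

Conversely, suppose $\det h$ is trivial in $\Gamma$. The sign of $\det h$ is determined by the signature. So by (F3), $h$ has an orthogonal basis $(e_\nu)$ with $h(e_\nu,e_\nu)=\pm1$. The lattice $\Lambda=\bigoplus_\nu\mathbb Z[i]e_\nu$ is $\iota$-stable and self-dual for $\psi$. The torus $V_{\mathbb R}/\Lambda$, with complex structure $J$ and polarization $\psi$, is as required. ∎

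**Lemma 3.3.** *Let $A$ be a complex abelian surface. Then $d_S\in\chi(A)$ if and only if $D_S$ embeds in $\operatorname{End}^0A$ as a unital algebra.*

*Proof.* Write $d=d_S$.

Suppose $D_S\subseteq\operatorname{End}^0A$. Averaging over $\iota$ gives an $\iota$-invariant rational polarization $\psi_0$. Put
$$\psi(x,y)=\psi_0(x,y)+d^{-1}\psi_0(jx,jy).$$
Then $(\iota,\psi)$ is a Gaussian structure, and $\psi(jx,jy)=d\,\psi(x,y)$. It follows that $j$ and $\iota j$ are self-adjoint for $\psi$. Since $\psi$ is alternating, $\psi(x,jx)=\psi(x,\iota jx)=0$. Therefore
$$h(x,jx)=0,\qquad h(jx,jx)=-\psi(jx,j\iota x)=-d\,h(x,x).$$
Choose $x$ with $h(x,x)\neq0$. In the basis $x,jx$ the determinant of $h$ is $-d\,h(x,x)^2$. So $d\in\chi(A)$.

Conversely, let $(\iota,\psi)$ be a Gaussian structure with $\det h=d$ in $\Gamma$. If $J=\pm\iota$, then $\operatorname{End}^0A\cong\operatorname{Mat}_2(\mathbb Q(i))$. This contains $D_S$, because $\mathbb Q(i)$ splits $D_S$.

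Assume $J\ne\pm\iota$, and regard $V_{\mathbb R}$ as a complex plane through $\iota$. Then $J$ is complex linear, preserves $h$, and has both eigenvalues $i$ and $-i$. In particular $\det J=1$. The form $h$ is positive on the first eigenline and negative on the second, so $\det h\in-d\,N(\mathbb Q(i)^\times)$. After rescaling the second vector of an orthogonal basis of $V$, we obtain an orthogonal basis with
$$h(e_1,e_1)=a,\qquad h(e_2,e_2)=-ad .$$
Define $j(xe_1+ye_2)=d\bar y\,e_1+\bar x\,e_2$. This is a rational endomorphism of $V$ with $j^2=d$ and $j\iota=-\iota j$. It remains to show that $j$ commutes with $J$.

Write $Je_1=\alpha e_1+\beta e_2$, so that $|\alpha|^2-d|\beta|^2=1$. The line orthogonal to $Je_1$ is spanned by $jJe_1=d\bar\beta e_1+\bar\alpha e_2$. Hence $Je_2=c\,jJe_1$ for some $c\in\mathbb C$. Now
$$1=\det J=c\,(|\alpha|^2-d|\beta|^2)=c .$$
Thus $Jje_1=Je_2=jJe_1$, and $Jje_2=dJe_1=jJe_2$. The antilinear maps $Jj$ and $jJ$ agree on a basis, so they are equal. ∎

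We return to the field $k$. Let $Z\subseteq M_4(k)$ consist of the points whose polarized abelian variety has an automorphism of square $-1$.

The set $Z$ is Zariski closed, since it is the union of the fixed loci of the elements $\gamma\in\mathrm{Sp}_8(\mathbb Z/3)$ with $\gamma^2=-1$. Indeed, an automorphism of square $-1$ induces such a $\gamma$ on the 3-torsion. Conversely, a point fixed by $\gamma$ has an automorphism $\iota$ inducing $\gamma$, and then $-\iota^2=1$ by (F5).

**Proposition 3.4.** *Let $A,A'$ be abelian surfaces over $k$ with $\operatorname{Hom}(A,A')=0$. Then $A\times A'$ is isogenous to a member of $Z$ if and only if some $D_S$ embeds in both $\operatorname{End}^0A$ and $\operatorname{End}^0A'$.*

*Proof.* By (F1) we may assume $k=\mathbb C$. By Lemmas 3.1 and 3.2, the first condition says that $1\in\chi(A)\chi(A')$. Since $\Gamma$ has exponent 2, this means $\chi(A)\cap\chi(A')\ne\emptyset$. Apply Lemma 3.3. ∎

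## 4. Proof of Theorem C(1)

For $a\in M_2(k)$ and $e\in M_1(k)$, let $A_a$ and $E_e$ be the corresponding surface and elliptic curve. Put $F_e=\operatorname{End}^0E_e$, which is ℚ or an imaginary quadratic field. Define
$$R(a,e)\iff A_a\text{ is simple and }A_a\times E_e^2\text{ is isogenous to a member of }Z.$$

The relation $R$ is definable in $(k,+,\cdot,\mathrm{Isog}_4)$. Indeed, $Z$ is closed, and taking products gives morphisms between the moduli spaces. Moreover, $A_a$ is simple exactly when $A_a^2$ is not isogenous to a product of four elliptic curves.

Let $Q$ be the set of $a$ such that $A_a$ is simple and some $D_S$ embeds in $\operatorname{End}^0A_a$. For $a\in Q$, the algebra $\operatorname{End}^0A_a$ is a division algebra acting on a four-dimensional ℚ-vector space, so it equals $D_S$. Hence $S$ is nonempty, and it is determined by $a$ as the set of odd ramified primes. Denote it by $S(a)$. By (F4) and (F1), every nonempty finite subset of $\mathcal P$ is $S(a)$ for some $a\in Q$.

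We have $\operatorname{End}^0(E_e^2)=\operatorname{Mat}_2(F_e)$, and $D_S$ embeds in this algebra exactly when $F_e$ splits $D_S$. A quadratic field splits a quaternion algebra over ℚ exactly when no ramified place of the algebra splits in the field. Also $\operatorname{Hom}(A_a,E_e^2)=0$ when $A_a$ is simple. Proposition 3.4 therefore gives:

> **(∗)** $R(a,e)$ holds if and only if $a\in Q$, the field $F_e$ is imaginary quadratic, and no prime ramified in $D_{S(a)}$ splits in $F_e$.

Every imaginary quadratic field is $F_e$ for some $e$. So the Chinese remainder theorem gives:

> **(∗∗)** For every finite set $T$ of primes and every prime $q\notin T$, there is $e$ such that $F_e$ is imaginary quadratic, $q$ splits in $F_e$, and no prime of $T$ splits in $F_e$.

In particular, $Q=\{a:\exists e\,R(a,e)\}$ is definable.

Fix $a_0\in Q$ with $S(a_0)=\{3\}$. Its algebra is ramified exactly at 2 and 3. For $a,a'\in Q$ define
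$$a\preceq a'\iff\forall e\,\big(R(a_0,e)\wedge R(a',e)\rightarrow R(a,e)\big).$$
We claim that
$$a\preceq a'\iff S(a)\setminus\{3\}\subseteq S(a')\setminus\{3\}.$$

Suppose the inclusion holds. Then every prime ramified in $D_{S(a)}$ is ramified in $D_{S(a_0)}$ or in $D_{S(a')}$. So $a\preceq a'$ by (∗).

Suppose it fails, and choose $q\in S(a)\setminus(S(a')\cup\{3\})$. Apply (∗∗) with $T=S(a')\cup\{2,3\}$. By (∗), the resulting $e$ satisfies $R(a_0,e)$ and $R(a',e)$, but not $R(a,e)$. This proves the claim.

The map $a\mapsto S(a)\setminus\{3\}$ sends $Q$ onto the set of all finite subsets of the infinite set $\mathcal P\setminus\{3\}$. By the claim, the preimages of inclusion and equality are definable. So this map is an interpretation of $\mathrm{Fin}$. ∎

## 5. Proofs of Theorems C(2) and A

Let $K=k(X)$, where $X$ is a smooth connected projective curve of genus $g_X$. The constants are definable by the usual argument:
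$$k=\{x\in K:\exists y\ \ y^2=x^{2g_X+3}+1\}.$$
Indeed, the displayed curve has genus $g_X+1$, so it receives no nonconstant map from $X$.

For a smooth connected projective curve $C$ and an abelian variety $B$ over $k$, we have $B(k(C))\cong B(k)\oplus\operatorname{Hom}(\operatorname{Jac}C,B)$. Since $B(k)$ is divisible,
$$\big|B(k(C))/2B(k(C))\big|=2^{\,r(\operatorname{Jac}C,\,B)}.\tag{1}$$

For elliptic curves, (1) is the device used in [Sc, §3]. An abelian variety of higher dimension need not be a Jacobian. We therefore replace it by a family of curves and take a minimum over that family.

Fix projective embeddings of $X$ and of an abelian variety $A$ of dimension $g\ge1$. Give $Y=X\times A$ the Segre embedding, so that hyperplanes are given by bilinear forms $H(x,y)$. Call a tuple $\mathbf H=(H_1,\dots,H_g)$ of hyperplanes over $k$ *good* if the scheme $Y\cap H_1\cap\dots\cap H_\nu$ is smooth of pure dimension $g+1-\nu$ for each $\nu\le g$. By (F6), the last intersection $C_{\mathbf H}$ is then a smooth connected curve.

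**Lemma 5.1.** *For every abelian variety $B$ over $k$,*
$$\min_{\mathbf H\ \mathrm{good}}r(\operatorname{Jac}C_{\mathbf H},B)=r(\operatorname{Jac}X,B)+r(A,B).$$

*Proof.* The right side is $r(\operatorname{Alb}Y,B)$, because $\operatorname{Alb}Y=\operatorname{Jac}X\times A$. For good $\mathbf H$, the map $\operatorname{Jac}C_{\mathbf H}\to\operatorname{Alb}Y$ is surjective by (F6). This proves the inequality $\ge$.

To find $\mathbf H$ giving equality, we may replace $k$ by a countable algebraically closed field of definition of the data, and so assume $k\subseteq\mathbb C$. By Bertini's theorem, choose $H_1,\dots,H_{g-1}$ cutting out successive smooth sections, ending in a surface $\Sigma$. If $g=1$, put $\Sigma=Y$. By (F6), $H^1(Y,\mathbb Q)=H^1(\Sigma,\mathbb Q)$.

Choose a Lefschetz pencil of hyperplane sections of $\Sigma$ defined over $k$. Let $U\subseteq\mathbb P^1$ parametrize its smooth members $C_u$, and let $\mathcal J\to U$ be their relative Jacobian. Each $C_u$ with $u\in U(k)$ is $C_{\mathbf H}$ for some good $\mathbf H$. By (F2), it suffices to prove
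$$r(\mathcal J_{\bar\eta},B)\le r(\operatorname{Alb}Y,B).\tag{2}$$

The group $\operatorname{Hom}(\mathcal J_{\bar\eta},B)$ is finitely generated. So there is a connected finite étale cover $U'$ of a dense open subset of $U$ over which all its elements extend to homomorphisms $f:\mathcal J_{U'}\to B\times U'$. Fix $u'\in U'(k)$, lying over $u\in U(k)$. The specialization map $f\mapsto f_{u'}$ is injective.

Consider the subspace $f_{u'}^*H^1(B,\mathbb Q)\subseteq H^1(C_u,\mathbb Q)$. It is fixed pointwise by the image of $\pi_1(U'(\mathbb C))$, which has finite index in $\pi_1(U(\mathbb C))$. So it is fixed by a positive power of each transvection $\tau$ in (F6). Since
$$\tau^n(x)=x\pm n\langle x,\delta\rangle\delta,$$
it is fixed by each $\tau$, and hence by the whole monodromy group. By (F6), it lies in the image of $H^1(Y,\mathbb Q)$.

Let $P$ be the identity component of the kernel of $\operatorname{Jac}C_u\to\operatorname{Alb}Y$. We have shown that every $f_{u'}$ vanishes on $H_1(P,\mathbb Q)$, and therefore on $P$. So $f_{u'}$ factors through $(\operatorname{Jac}C_u)/P$, which is isogenous to $\operatorname{Alb}Y$. This proves (2). ∎

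**Proposition 5.2.** *Let $\mathcal A\to W$ and $\mathcal B\to W'$ be projective abelian schemes over $k$-varieties. For each $n$, the set*
$$\{(w,w')\in W(k)\times W'(k): r(A_w,B_{w'})=n\}$$
*is definable in $K$.*

*Proof.* Passing to finite open covers, we may assume that the bases are affine and that both families are embedded in trivial projective bundles. We may also assume that the fibres $A_w$ have constant dimension $g\ge1$ and constant degree $m$.

The condition that $\mathbf H$ is good for $A_w$ is constructible in $(w,\mathbf H)$. It is therefore definable in $k$, and so in $K$.

Let $\xi\in X(K)$ be the generic point of $X$, which we use as a parameter. Let $\mathbf H$ be good for $A_w$. Any $g$ linear forms have a common zero on $A_w$, so $C_{\mathbf H}\to X$ is surjective. Its generic fibre is
$$\operatorname{Spec}k(C_{\mathbf H})=(A_w)_K\cap\{H_1(\xi,y)=\dots=H_g(\xi,y)=0\}.\tag{3}$$
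By Bézout's theorem this scheme has degree $m$ over $K$. Hence a field extension $L/K$ of degree $m$ is $K$-isomorphic to $k(C_{\mathbf H})$ exactly when the right side of (3) has an $L$-point.

The extensions of degree $m$ are the fields $L_f=K[z]/(f)$, with $f$ monic and irreducible of degree $m$. They are interpretable in $K$ uniformly in the coefficients of $f$. The groups $B_{w'}(L_f)$ are interpretable uniformly in $(w',f)$, because $\mathcal B$ and the graph of its group law are given by finitely many equations.

By (1), the condition $r(\operatorname{Jac}C_{\mathbf H},B_{w'})=n$ is thus equivalent to the following first-order condition on $(w,\mathbf H,w')$:

> There is a monic irreducible $f$ of degree $m$ such that the right side of (3) has an $L_f$-point and $B_{w'}(L_f)/2B_{w'}(L_f)$ has exactly $2^n$ elements.

It follows that, for each $n$, the condition that the minimum in Lemma 5.1 equals $n$ is definable in $(w,w')$.

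Applying (1) with $C=X$ shows that each condition $r(\operatorname{Jac}X,B_{w'})=n$ is definable too. This rank is at most $4g_X\dim B_{w'}$, so it takes only finitely many values. Lemma 5.1 now expresses $r(A_w,B_{w'})=n$ as a finite disjunction of definable conditions. ∎

**Proof of Theorem C(2).** Up to isogeny, write $A=\prod G_\nu^{a_\nu}$ and $B=\prod G_\nu^{b_\nu}$, with the $G_\nu$ simple and pairwise non-isogenous. Then
$$r(A,A)-2r(A,B)+r(B,B)=\sum_\nu(a_\nu-b_\nu)^2\,r(G_\nu,G_\nu).$$
So $A$ and $B$ are isogenous exactly when $r(A,A)=r(A,B)=r(B,B)$. In dimension $g$ these ranks are at most $4g^2$. Apply Proposition 5.2 to the universal family over $M_g$. ∎

**Proof of Theorem A.** By Theorem C, the field $K$ interprets $\mathrm{Fin}$. This partial order has infinite chains, which gives the strict order property.

For TP₂, let $\varphi(x;y)$ say that $x$ is a singleton contained in $y$. Given $n$, identify $n^n$ points of the ground set with the functions $\sigma:\{1,\dots,n\}\to\{1,\dots,n\}$. Put $b_{\mu\nu}=\{\sigma:\sigma(\mu)=\nu\}$. The sets in each row are disjoint, and $\sigma\in\bigcap_\mu b_{\mu,\sigma(\mu)}$ for every $\sigma$. ∎

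## 6. Proof of Theorem B

Any function field $K$ is a function field in one variable over some subfield $k$, which we may take to be algebraically closed in $K$. Finite extensions of $K$ are interpretable in $K$, so it suffices to prove TP₂ for one of them.

**Positive characteristic $p$.** This case is known. Let $\pi$ be a uniformizer at a place of $K/k$. A nonzero $\mathbb F_p$-linear combination of the elements $\pi^{-n}$, with $n>0$ and $p\nmid n$, has negative valuation prime to $p$. So it is not of the form $x^p-x$. Thus $K$ has infinitely many Artin–Schreier extensions. A field without TP₂ has only finitely many [CKS, Theorem 3.1].

**Characteristic 0.** If some finite extension of $k$ is algebraically closed, apply Theorem A to the corresponding constant extension of $K$. Assume from now on that none is. We use cosets of norm groups, in the spirit of the chain condition in [CKS].

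*Step 1: preparing the constants.* After a finite constant extension, $K/k$ has a place of degree 1. Choose a nontrivial finite Galois extension of $k$ and a subgroup of prime order $\ell$ in its Galois group. Replace $k$ by the fixed field of this subgroup, and then adjoin the $\ell$-th roots of unity.

The last extension has degree prime to $\ell$, so the new field $k$ still has a cyclic extension of degree $\ell$. By Kummer theory, some $a\in k^\times$ is not an $\ell$-th power.

*Step 2: choosing places.* By Riemann–Roch, some $t\in K$ has its only pole at the place of degree 1, with order prime to $\ell$. Then $[K:k(t)]$ is prime to $\ell$. So for each $c\in k$, the function $t-c$ has a zero of degree prime to $\ell$.

Taking norms shows that $a$ is not an $\ell$-th power in the residue field of such a place. Since $k$ is infinite, there are infinitely many such places. Given $n\ge2$, choose distinct ones $v_{\mu\nu}$ for $1\le\mu,\nu\le n$, normalized to have value group ℤ.

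*Step 3: norm groups.* By weak approximation, choose $x_\mu\in K$ with residue $a$ at every place in row $\mu$, and residue 1 at every place in the other rows. Put
$$L_\mu=K(x_\mu^{1/\ell}),\qquad N_\mu=N_{L_\mu/K}(L_\mu^\times).$$
The extension $L_\mu/K$ has degree $\ell$. The places in row $\mu$ are inert in it, so
$$v_{\mu\nu}(N_\mu)\subseteq\ell\mathbb Z.\tag{4}$$
The places in the other rows split completely in $L_\mu$, by Hensel's lemma.

*Step 4: the array.* Let $L^\mu$ be the compositum of the fields $L_{\mu'}$ with $\mu'\ne\mu$. All places in row $\mu$ split completely in $L^\mu$. By weak approximation, choose $\beta_{\mu\nu}\in L^\mu$ with valuation 1 at one place above $v_{\mu\nu}$, and valuation 0 at all other places above row $\mu$.

Put $b_{\mu\nu}=N_{L^\mu/K}(\beta_{\mu\nu})$. Then $v_{\mu\nu'}(b_{\mu\nu})$ is 1 if $\nu'=\nu$, and 0 otherwise. By (4), the cosets $b_{\mu1}N_\mu,\dots,b_{\mu n}N_\mu$ are pairwise disjoint.

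By transitivity of norms, $b_{\mu\nu}\in N_{\mu'}$ whenever $\mu'\neq\mu$. Hence, for every function $\sigma:\{1,\dots,n\}\to\{1,\dots,n\}$,
$$\prod_{\mu}b_{\mu,\sigma(\mu)}\ \in\ \bigcap_\mu b_{\mu,\sigma(\mu)}N_\mu .$$

All these cosets are instances of one formula $\varphi(x;y,z)$, independent of $n$. It says that $x\neq0$ and that $x$ is $y$ times the norm of an element of $K[T]/(T^\ell-z)$. This formula has TP₂. ∎
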